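\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\chidp}{\chi_{\mathrm{DP}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Local densities and Vu's colouring conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Vu's conjecture from 2002: a graph of maximum degree at most $\Delta$ in which any two vertices have at most $\zeta\Delta$ common neighbours has list chromatic number at most $(\zeta+o(1))\Delta$. More strongly, a graph that needs $\zeta\Delta$ colours contains a nearly complete bipartite subgraph with one side of size about $\zeta\Delta$ and the other of size linear in $\Delta$. This holds even for correspondence colouring. As applications we bound the chromatic number by a single local flag density, the chromatic index of $t$-simple hypergraphs, and the strong chromatic index in terms of the codegree.
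\end{abstract}

\section{Introduction}
\label{sec:intro}

We prove a sharp colouring theorem whose hypothesis concerns \emph{local densities}, that is, subgraph counts normalised by the maximum degree. Davey, Hurley, de Joannis de Verclos, Kang and Volec~\cite{local} developed local flag algebras to bound such densities, chiefly with colouring in view~\cite{companion}. To pass from a density to a colouring they use the sparse colouring lemma of Hurley, de Joannis de Verclos and Kang~\cite{HJK}. That passage is lossy: however good the density bound, the lemma saves at most a third of the colours. A conjecture of Vu predicts that one natural local parameter, the codegree, controls the number of colours with no loss at all.

\begin{conjecture}[Vu~\cite{Vu}]
\label{conj:vu}
Fix $\zeta,\eps>0$ and let $\Delta$ be sufficiently large. If $G$ has maximum degree at most $\Delta$ and any two distinct vertices have at most $\zeta\Delta$ common neighbours, then $\chi_\ell(G)\le(\zeta+\eps)\Delta$.
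\end{conjecture}

For $\zeta\le1$, a clique on $\lfloor\zeta\Delta\rfloor$ vertices shows that the coefficient $\zeta$ cannot be lowered. For line graphs of linear hypergraphs the conjecture follows from Kahn's theorem~\cite{Kahn}, the list version of the Pippenger--Spencer theorem~\cite{PS}. Kelly, K\"uhn and Osthus~\cite{KKO} extended that case to unions of nearly disjoint graphs. For general graphs, the first progress was made in~\cite{HJK}, for $\zeta$ near $1$. For small $\zeta$, Bradshaw, Dhawan, Methuku and Wigal~\cite{BDMW} obtained $(\zeta^{1/32}+o(1))\Delta$ colours, and also treated common neighbourhoods of $s$ vertices. We know of no earlier proof of the conjectured bound, even for the independence number.

We prove the conjecture for every $s$ and for the correspondence chromatic number $\chidp$, which satisfies $\chi\le\chi_\ell\le\chidp$.

\begin{theorem}[codegree bound]
\label{thm:vu}
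Let $s\ge2$ and $\eps>0$. For all sufficiently large $\Delta$ and all $\zeta\ge0$, if $G$ has maximum degree at most $\Delta$ and any $s$ distinct vertices have at most $\zeta\Delta$ common neighbours, then
\[
\chidp(G)\le(\zeta+\eps)\Delta .
\]
\end{theorem}

In fact only sets of linear size matter. For a nonempty $F\subseteq V(G)$, define its \emph{approximate common neighbourhood}
\[
\Gamma_\delta(F)=\Gamma^G_\delta(F):=\{u\in V(G): |N(u)\cap F|\ge(1-\delta)|F|\}.
\]

\begin{theorem}[local density bound]
\label{thm:main}
For every $\eps>0$ there is $\eta>0$ such that the following holds for all sufficiently large $\Delta$ and all $\zeta\ge0$. If $G$ has maximum degree at most $\Delta$ and $|\Gamma_\eps(F)|\le\zeta\Delta$ whenever $|F|\ge\eta\Delta$, then
\[
\chidp(G)\le(\zeta+\eps)\Delta .
\]
\end{theorem}

A violation of this hypothesis is large enough to be detected by local densities. Indeed one density suffices, that of $K_{2,j}$ rooted on its small side.

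\begin{corollary}[a single flag]
\label{cor:flag}
For every $\eps>0$ there is an integer $j$ such that, for all sufficiently large $\Delta$, every graph $G$ of maximum degree at most $\Delta$ satisfies
\[
\chidp(G)\le(\rho_j^{1/j}+\eps)\Delta,
\qquad\text{where}\quad
\rho_j:=\max_{v}\ \Delta^{-j-1}\sum_{w\ne v}|N(v)\cap N(w)|^j .
\]
\end{corollary}

The second application is to hypergraphs, where repeated edges are allowed.

\begin{corollary}[hypergraph edge-colouring]
\label{cor:hyper}
For all integers $R\ge t\ge1$ and $\eps>0$ there is $\eta>0$ such that the following holds for all sufficiently large $D$. Suppose a hypergraph has edges of size at most $R$ and maximum degree at most $D$, and any $t+1$ vertices lie together in at most $\eta D$ edges. Then its list chromatic index is at most $(t+\eps)D$.
\end{corollary}

The case $t=1$ is Kahn's theorem. Alon and Kim~\cite{AK} conjectured that $(t-1+1/t+\eps)D$ colours suffice for uniform hypergraphs in which two edges share at most $t$ vertices; see Frederickson, Hao and Kelly~\cite{FHK} for recent progress. Corollary~\ref{cor:hyper} comes within less than $1$ of their coefficient, whatever the uniformity.

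The third application is to the problem behind~\cite{local,companion}. Erd\H{o}s and Ne\v{s}et\v{r}il conjectured that the strong chromatic index $\chi'_s(G)=\chi(L(G)^2)$ is at most $\frac54\Delta(G)^2$. Lu, Qiao, Ying and Song~\cite{LQYS} proved the corresponding clique bound, and Wang~\cite{Wang} proved $\chi'_s(G)\le1.3332\,\Delta(G)^2$ for large degree. Much smaller bounds hold when a fixed complete bipartite graph is excluded~\cite{Vu,BBDX}. We allow one side of the excluded graph to have linear size.

\begin{theorem}[strong edge-colouring]
\label{thm:strong}
Under the hypotheses of Theorem~\ref{thm:vu},
\[
\chi'_s(G)\le\chidp(L(G)^2)\le(2\zeta+\eps)\Delta^2 .
\]
In particular, the Erd\H{o}s--Ne\v{s}et\v{r}il bound holds for large $\Delta$ whenever $\zeta$ is a constant below $5/8$.
\end{theorem}

Blowups have $\zeta=1$, so this does not settle the Erd\H{o}s--Ne\v{s}et\v{r}il conjecture in general. Nor do we address the pentagon conjecture of~\cite{local}.

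The proof runs as follows. We grow a random independent set $I$ in a bounded number of rounds. Each vertex is activated at a rate inversely proportional to its exact probability of being available, so all vertices join $I$ with the same probability. The rounds are those of the R\"odl nibble~\cite{Rodl}. Equalising probabilities is a familiar device there~\cite{Kahn,MR}, and the use of bounded-depth explorations recalls Spencer's branching-process analysis~\cite{Spencer}.

Unlike in a standard nibble, we do not track degrees or codegrees from round to round. We use instead an \emph{avoidance theorem}, which bounds the probability of being available from below by a constant that does not depend on the number of rounds. Its proof splits a neighbourhood into nearly independent pieces, each inside a region of size $O(\Delta)$. If many vertices were almost always blocked from within one region, a large subfamily of them would have neighbourhoods that look like independent samples from a common profile $W$. Only the points where $W$ is close to $1$ can block the whole subfamily, and there are at most $\zeta\Delta$ of those. The few vertices that escape this argument are allowed to override some of their neighbours.

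\paragraph{Note on AI and verification.}
This paper was written by an AI system. The proofs use no computation and have not been machine-checked.

\paragraph{Organisation.}
Section~\ref{sec:recap} lists the results we quote. Section~\ref{sec:framework} develops local random sets and proves the avoidance theorem. Section~\ref{sec:fractional} constructs the random independent set. Section~\ref{sec:integral} turns it into a colouring and proves Theorems~\ref{thm:vu} and~\ref{thm:main}. Section~\ref{sec:applications} contains the three applications.

\section{Standard tools: brief recap}
\label{sec:recap}

All graphs are finite. A \emph{cover} is a graph $H$ whose vertex set is partitioned into independent sets $L_v$, called \emph{lists}, so that every vertex has at most one neighbour in each list. It is a cover \emph{of $G$} if the lists are indexed by $V(G)$ and edges of $H$ only join lists with adjacent indices. An \emph{independent transversal} is an independent set with one vertex in each list. Following Dvo\v{r}\'ak and Postle~\cite{DP}, $\chidp(G)$ is the least $k$ such that every cover of $G$ with lists of size $k$ has an independent transversal. Greedy colouring gives $\chidp(G)\le\Delta(G)+1$.

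\begin{lemma}[local lemma; see~\cite{MR}]
\label{lem:lll}
Consider finitely many events, each determined by a subset of a family of independent random variables. Suppose that for each event $A$, the probabilities of the events sharing a variable with $A$, including $A$ itself, sum to at most $1/4$. Then with positive probability no event occurs.
\end{lemma}

\begin{lemma}[moment inequality~{\cite[Theorem~2]{BBLM}}]
\label{lem:bblm}
Let $X$ be a bounded function of independent variables $\omega=(\omega_z)$. Let $X^{(z)}$ be its value after $\omega_z$ is independently resampled, and put $\mathcal V=\sum_z\E[(X-X^{(z)})^2\mid\omega]$. Then for $p\ge2$,
\[
\|X-\E X\|_p\le4\sqrt{p\,\|\mathcal V\|_{p/2}} .
\]
\end{lemma}

The last tool is needed only for Theorem~\ref{thm:strong}.

\begin{lemma}[weak regularity~\cite{FK}]
\label{lem:fk}
For every $\theta>0$ there is $N$ with the following property. Let $A$ be the adjacency function of a graph on $n$ vertices. Every partition of the vertices into two classes has a refinement with at most $N$ parts such that
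\[
\Bigl|\sum_{a,c}f(a)g(c)\bigl(A(a,c)-\bar A(a,c)\bigr)\Bigr|\le\theta n^2
\]
for all $[0,1]$-valued $f,g$. Here $\bar A(a,c)$ is the average of $A$ over the product of the parts containing $a$ and $c$.
\end{lemma}

\section{The local random set framework}
\label{sec:framework}

In this section $G$ is a graph of maximum degree at most $D$, with vertex set $V$.

\subsection{Local random sets and decorrelation}

Give the vertices independent random \emph{marks} $\omega=(\omega_u)_{u\in V}$, each taking finitely many values. A vertex is \emph{active} if its mark is not $0$.

\begin{definition}[local random set]
\label{def:local}
Let $M,r\ge1$. A random set $I=I(\omega)\subseteq V$ is \emph{$(M,r)$-local} if
\begin{enumerate}[label=(\roman*)]
\item every vertex is active with probability at most $M/D$;
\item every vertex of $I$ is active; and
\item whenever $u$ lies in exactly one of $I(\omega)$ and $I(\omega')$, there is a path of length at most $r$, possibly zero, from $u$ to a vertex $z$ with $\omega_z\ne\omega'_z$, such that each vertex of the path is active in $\omega$ or in $\omega'$.
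\end{enumerate}
For $B\subseteq V$ we write $q(B):=\Pp(I\cap B=\emptyset)$.
\end{definition}

By (i) and (ii), any $j$ distinct vertices all lie in $I$ with probability at most $(M/D)^j$. For distinct $u,w$, let $P_\ell(u,w)$ be the number of paths of length $\ell$ between them, and put
\[
\kappa(u,w):=\sum_{\ell=1}^{2r}(2M/D)^{\ell+1}P_\ell(u,w),\qquad \kappa(u,u):=0 .
\]
Extend $\kappa$ additively to sets in each argument. With $C:=\sum_{\ell=1}^{2r}(2M)^{\ell+1}$ we have
\begin{equation}
\label{eq:kappa}
\kappa(u,w)\le C/D^2,\qquad \kappa(u,V)\le C/D .
\end{equation}

\begin{lemma}[decorrelation]
\label{lem:decor}
If $I$ is $(M,r)$-local and $B_1,\dots,B_n$ are pairwise disjoint, then
\[
q(B_1\cup\dots\cup B_n)\ge\prod_i q(B_i)-\sum_{i<j}\kappa(B_i,B_j).
\]
\end{lemma}

\begin{proof}
By induction it suffices to treat $n=2$. Reveal the marks in $B_1$. Then, $r$ times over, reveal the marks of all neighbours of the active vertices revealed so far. The revealed set $Q$ consists of the vertices $z$ joined to $B_1$ by a path of length at most $r$ whose vertices, except perhaps $z$, are active. The revealed marks determine $I\cap B_1$: on a path as in (iii) starting in $B_1$, the first vertex whose two marks differ lies in $Q$.

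Let $\omega'$ be an independent copy of $\omega$, and let $\omega''$ agree with $\omega'$ on $Q$ and with $\omega$ elsewhere. Conditionally on what was revealed, $\omega''$ has the original product law. Hence
\[
\Pp\bigl(I(\omega)\cap B_1=\emptyset,\ I(\omega'')\cap B_2=\emptyset\bigr)=q(B_1)q(B_2).
\]
Suppose $I(\omega)\cap B_2\ne I(\omega'')\cap B_2$. By (iii), a path of length at most $r$ joins $B_2$ to a vertex of $Q$, and each of its vertices is active in $\omega$ or in $\omega'$. So some path of length between $1$ and $2r$ joins $B_1$ to $B_2$ and has the same property. The union bound shows that this has probability at most $\kappa(B_1,B_2)$.
\end{proof}

\subsection{Homogeneous subfamilies}

The next lemma is an energy increment argument of the kind used in~\cite{FK}.

\begin{lemma}[homogeneous subfamily]
\label{lem:homog}
Let $(f_x)_{x\in F}$ be a nonempty finite family of vectors of norm at most $1$ in a real inner product space, and let $\theta>0$. There is $F'\subseteq F$ with $|F'|\ge e^{-1/\theta}|F|$ such that, for $x$ uniform in $F'$ and $W:=\E_x f_x$,
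\[
\bigl\|\E_x f_x^{\otimes j}-W^{\otimes j}\bigr\|^2\le2j\sqrt\theta\qquad\text{for all }j\ge1 .
\]
\end{lemma}

\begin{proof}
Write $W_S$ for the mean of the vectors indexed by a nonempty $S\subseteq F$. Choose $F'$ to maximise $\|W_S\|^2+\theta\ln|S|$. Comparison with $S=F$ gives the bound on $|F'|$.

Split $F'$ into nonempty parts with proportions $p_1,p_2$ and means $W_1,W_2$. Maximality gives $\|W_i\|^2-\|W\|^2\le\theta\ln(1/p_i)$, so
\[
\sum_i p_i\|W_i-W\|^2=\sum_i p_i\bigl(\|W_i\|^2-\|W\|^2\bigr)\le\theta\ln2\le\theta .
\]
Given $g$ with $\|g\|\le1$, split $F'$ according to whether $\ip{g}{f_y-W}$ is positive. If one part is empty, all these numbers vanish, since their mean is zero. Otherwise Cauchy--Schwarz applies, and in both cases
\begin{equation}
\label{eq:homog}
\E_y\bigl|\ip{g}{f_y-W}\bigr|\le\sqrt\theta .
\end{equation}
With $x,y$ independent and uniform in $F'$, the squared norm in the statement equals
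\[
\E_{x,y}\bigl[\ip{f_x}{f_y}^j-\ip{f_x}{W}^j\bigr]+\E_x\bigl[\ip WW^j-\ip{W}{f_x}^j\bigr].
\]
The map $z\mapsto z^j$ is $j$-Lipschitz on $[-1,1]$. So~\eqref{eq:homog}, with $g=f_x$ and with $g=W$, bounds each term by $j\sqrt\theta$.
\end{proof}

\subsection{Avoidance in a bounded region}

\begin{definition}[light random set]
Let $H$ be a spanning subgraph of $G$, and let $0<\delta<1$, $t\ge1$ and $m>0$. A random set $I$ is \emph{$(\delta,t,m)$-light for $H$} if $\Pp(u\in I)\le t/D$ for every $u$, and
\[
\E\,|I\cap\Gamma^H_\delta(F)|\le1-\delta\qquad\text{whenever }|F|\ge m .
\]
\end{definition}

Put
\begin{equation}
\label{eq:c}
c_0=c_0(\delta,t):=\tfrac12\delta\,e^{-t/\delta^2},\qquad c=c(\delta,t):=\tfrac12e^{-t/c_0}.
\end{equation}
It is essential that these constants do not depend on $M$ or $r$.

\begin{lemma}[avoidance in a region]
\label{lem:region}
For all $\delta,t,M,L$ there is $K$ with the following property. Let $I$ be $(M,r)$-local and $(\delta,t,m)$-light for $H$, and let $R\subseteq V$ have size at most $LD$. Then fewer than $Km$ vertices $x$ satisfy $q(N_H(x)\cap R)<c_0$.
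\end{lemma}

\begin{proof}
Choose $\theta>0$ with $\theta^{1/4}e^{2M\sqrt L}\le c_0$, and put $K=e^{1/\theta}$. Suppose the set $F$ of such vertices has size at least $Km$. Equip the functions on $R$ with the inner product $\ip fg=D^{-1}\sum_{u\in R}f(u)g(u)$. The indicator $f_x$ of $N_H(x)\cap R$ has norm at most $1$. Take $F'$ and $W$ from Lemma~\ref{lem:homog}, so that $|F'|\ge m$ and $W$ takes values in $[0,1]$.

For $g\colon R\to[0,1]$, expanding the product gives
\[
\Psi(g):=\E\prod_{u\in I\cap R}(1-g(u))=1+\sum_{j\ge1}\frac{(-1)^j}{j!}\sum_{\mathbf u\in R^j}p(\mathbf u)\,g^{\otimes j}(\mathbf u).
\]
Here $p(\mathbf u)$ is the probability that all entries of $\mathbf u$ lie in $I$ if they are distinct, and is zero otherwise. Since $p(\mathbf u)\le(M/D)^j$, Cauchy--Schwarz gives $|\sum_{\mathbf u}p(\mathbf u)\Phi(\mathbf u)|\le(M\sqrt L)^j\|\Phi\|$ for every function $\Phi$ on $R^j$. Therefore, with $x$ uniform in $F'$,
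\begin{equation}
\label{eq:compare}
|\E_x\Psi(f_x)-\Psi(W)|\le\sum_{j\ge1}\frac{(M\sqrt L)^j}{j!}\sqrt{2j}\;\theta^{1/4}\le\theta^{1/4}e^{2M\sqrt L}\le c_0 .
\end{equation}

We now bound $\Psi(W)$ from below. The set $Y=\{u\in R:W(u)\ge1-\delta\}$ lies in $\Gamma^H_\delta(F')$. By lightness, the event $\mathcal E=\{I\cap Y=\emptyset\}$ has probability $\pi\ge\delta$. For $u\in R\setminus Y$ we have $1-W(u)\ge e^{-W(u)/\delta}$. Also $\sum_uW(u)\le D$, so $\Sigma:=\sum_{u\in I\cap R}W(u)$ satisfies $\E\Sigma\le t$. By Jensen's inequality,
\[
\Psi(W)\ge\pi\,\E\bigl[e^{-\Sigma/\delta}\mid\mathcal E\bigr]\ge\pi e^{-t/(\delta\pi)}\ge\delta e^{-t/\delta^2}=2c_0 .
\]
Now~\eqref{eq:compare} gives $\E_x\Psi(f_x)\ge c_0$. But $\Psi(f_x)=q(N_H(x)\cap R)<c_0$ for every $x\in F'$, a contradiction.
\end{proof}

\subsection{The avoidance theorem}

\begin{theorem}[avoidance]
\label{thm:avoid}
For all $\delta,t,M,r$ there is $K=K(\delta,t,M,r)$ with the following property. Let $D\ge2t$, and let $I$ be $(M,r)$-local and $(\delta,t,m)$-light for $H$. Then there are deterministic sets $J_x\subseteq N_H(x)$, for $x\in V$, such that
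\begin{enumerate}[label=(\alph*)]
\item every vertex lies in at most $Km$ of the sets $J_x$, and
\item $q(N_H(x)\setminus J_x)\ge c(\delta,t)$ for every $x$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $C$ from~\eqref{eq:kappa}, and put $\beta=c/(2C+2)$ and $h=\lceil\beta^{-2}\rceil$. For each vertex $u$ define
\begin{align*}
R_0(u)&:=\{w:\kappa(u,w)\ge\beta/D^2\},\\
R_{i+1}(u)&:=R_i(u)\cup\{w:\kappa(w,R_i(u))\ge\beta^2/D\}.
\end{align*}
By~\eqref{eq:kappa}, $|R_0(u)|\le CD/\beta$ and $|R_{i+1}(u)|\le(1+C/\beta^2)|R_i(u)|$. So $|R_h(u)|\le LD$, where $L$ depends only on $\delta,t,M,r$. Set
\[
J_x:=\{u\in N_H(x):q(N_H(x)\cap R_h(u))<c_0\}.
\]
Lemma~\ref{lem:region}, applied to $R=R_h(u)$, gives (a).

To prove (b), we partition $N_H(x)\setminus J_x$ into nearly independent pieces. Start with $B=N_H(x)\setminus J_x$. As long as some $u\in B$ has $|B\cap R_0(u)|\ge\beta D$, do the following. Since $|B|\le D$, there is $i<h$ with
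\[
|B\cap(R_{i+1}(u)\setminus R_i(u))|\le\beta^2D .
\]
Make $P=B\cap R_i(u)$ a piece and remove it from $B$. As $u\notin J_x$, we have $q(P)\ge c_0$. Each remaining vertex $w$ has $\kappa(w,P)\le C/D$, and has $\kappa(w,P)<\beta^2/D$ if it is outside $R_{i+1}(u)$. Hence
\[
\kappa(P,B\setminus P)\le(C+1)\beta^2 .
\]
Each such piece has at least $\beta D$ vertices, so there are at most $1/\beta$ of them.

When no such $u$ is left, every $u\in B$ satisfies
\[
\kappa(u,B)\le\beta D\cdot\frac C{D^2}+D\cdot\frac\beta{D^2}=\frac{(C+1)\beta}{D}.
\]
Make each remaining vertex a piece on its own. These pieces have $q(P)\ge1-t/D\ge c_0$.

The sum of $\kappa(P,P')$ over all pairs of distinct pieces is at most $2(C+1)\beta=c$. Every piece has $q(P)\ge c_0$ and $1-q(P)\le t|P|/D$. Thus
\[
\prod_Pq(P)\ge\prod_P\exp\Bigl(-\frac{1-q(P)}{c_0}\Bigr)\ge e^{-t/c_0}=2c .
\]
Lemma~\ref{lem:decor} now gives (b).
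\end{proof}

\subsection{Concentration over disjoint sets}

\begin{lemma}[concentration]
\label{lem:conc}
Fix $M,r,\ell$ and let $D$ be sufficiently large. Let $I$ be $(M,r)$-local, and let $B_1,\dots,B_n$ be pairwise disjoint sets with $n\le D$ and $|B_j|\le D$. Let $X=\sum_j\xi_j$, where $\xi_j\in\{0,1\}$ is a function of $I\cap B_j$. Then
\[
\Pp\bigl(|X-\E X|\ge D^{2/3}\bigr)\le D^{-\ell}.
\]
\end{lemma}

\begin{proof}
Let $B=\bigcup_jB_j$, and let $U$ be the set of vertices within distance $r$ of $B$. Then $|U|=D^{O(1)}$, and $X$ depends only on the marks in $U$. Put $\Lambda=\lceil\ln^2D\rceil$. Call $\omega$ \emph{tame} if each $B_j$, and each $N_G(u)$ with $u\in U$, contains at most $\Lambda$ active vertices. This fails with probability at most $(n+|U|)M^\Lambda/\Lambda!$, which is smaller than any fixed power of $1/D$.

Let $\omega$ be tame and resample the mark of $z$. By Definition~\ref{def:local}(iii), a vertex of $B$ can enter or leave $I$ only if it is joined to $z$ by a path of length at most $r$ whose vertices other than $z$ are active. There are at most $\Lambda':=(\Lambda+1)^r$ such vertices. As the $B_j$ are disjoint, $|X-X^{(z)}|\le\Lambda'$.

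Let $P$ be the set of vertices joined to $B$ by a path of active vertices of length at most $r$. Then $|P|\le D\Lambda\Lambda'$. If $X^{(z)}\ne X$, then either $z\in P$, or $z\in B\cup N_G(P)$ changes from inactive to active. In the notation of Lemma~\ref{lem:bblm}, it follows that
\[
\mathcal V\le\Lambda'^2\Bigl(|P|+\frac MD\bigl(D^2+D|P|\bigr)\Bigr)=D^{1+o(1)}
\]
for tame $\omega$. For every $\omega$ we have $\mathcal V\le|U|D^2$. So $\|X-\E X\|_p\le D^{1/2+o(1)}$ for every fixed $p\ge2$, and Markov's inequality with $p$ large finishes the proof.
\end{proof}

\section{A fractional bound}
\label{sec:fractional}

The following theorem already gives the fractional version of Theorem~\ref{thm:main}. For the integral version we also need the independent set to be local.

\begin{theorem}[local independent sets]
\label{thm:indep}
For every $\delta\in(0,1/2)$ there are $M,r$ and $\eta>0$ such that the following holds for all sufficiently large $D$ and all $a\ge\delta D$. Let $G$ have maximum degree at most $D$, and suppose $|\Gamma_\delta(F)|\le a$ whenever $|F|\ge\eta D$. Then $G$ has an $(M,r)$-local random independent set $I$ with
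\[
\frac{1-2\delta}{a}\le\Pp(x\in I)\le\frac1a\qquad\text{for every vertex }x .
\]
\end{theorem}

\begin{proof}
Choose the constants in the order
\[
t=\frac1\delta,\quad c=c(\delta,t),\quad M=\frac tc,\quad r=\Bigl\lceil\frac{3M}\delta\Bigr\rceil,\quad K=K(\delta,t,M,r),\quad\eta=\frac{\delta}{3KM}.
\]
Put $p=(1-\delta)/a$, so that $p\le t/D$.

\emph{The rounds.} We construct random sets $\emptyset=I_0\subseteq I_1\subseteq\dots\subseteq I_r$, which need not be independent. In each round each vertex is \emph{activated}, independently of everything else, with some deterministic probability at most $M/(rD)$. The mark of a vertex records the rounds in which it has been activated, with $0$ meaning none. We maintain that $\Pp(x\in I_i)\le ip/r$, and that $I_i$ satisfies Definition~\ref{def:local} with $i$ in place of $r$.

Suppose $I_{i-1}$ has been constructed. It is $(M,r)$-local, and it is $(\delta,t,\eta D)$-light for $G$ because $pa=1-\delta$. Theorem~\ref{thm:avoid} provides sets $J_{x,i}\subseteq N(x)$, with each vertex in at most $K\eta D$ of them, such that
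\[
q_{x,i}:=\Pp\bigl(I_{i-1}\cap N(x)\subseteq J_{x,i}\bigr)\ge c .
\]
In round $i$, activate $x$ with probability $p/(rq_{x,i})\le M/(rD)$. Let $A_i$ be the set of vertices $x$ that are activated in round $i$ and satisfy $I_{i-1}\cap N(x)\subseteq J_{x,i}$. Then
\begin{equation}
\label{eq:marginal}
\Pp(x\in A_i)=p/r .
\end{equation}
Put $I_i=I_{i-1}\cup A_i$. Only active vertices lie in $I_i$. Whether $x\in I_i$ is determined by the mark of $x$ and the sets $I_j\cap N(x)$ with $j<i$. Condition (iii) for $I_i$ therefore follows by induction.

\emph{Removing conflicts.} Say that $x\in A_i$ \emph{survives round $i$} if none of the following happens:
\begin{enumerate}[label=(\arabic*)]
\item $x$ is activated in a later round;
\item a neighbour of $x$ is activated in round $i$;
\item for some $j>i$, a vertex $y$ with $x\in J_{y,j}$ is activated in round $j$.
\end{enumerate}
Let $I$ be the set of vertices that survive some round. Suppose $x\in A_i$ and $y\in A_j$ are adjacent, with $i\le j$. If $i=j$, then (2) applies to $x$. If $i<j$, then $x\in I_{j-1}\cap N(y)\subseteq J_{y,j}$, so (3) applies to $x$. Hence $I$ is independent.

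Whether $x\in I$ is determined by the marks of $x$ and its neighbours and the sets $I_j\cap N(x)$ with $j<r$. Thus $I$ is $(M,r)$-local.

The activations in (1)--(3) are independent of the event $x\in A_i$. The probability that at least one occurs is at most
\[
\frac MD+\frac Mr+K\eta M\le\delta .
\]
By (1), a vertex survives at most one round. So~\eqref{eq:marginal} gives $(1-\delta)p\le\Pp(x\in I)\le p$.
\end{proof}

\section{An integral bound}
\label{sec:integral}

We prove a statement about covers, in which only the degrees of the cover need be bounded.

\begin{theorem}[independent transversals]
\label{thm:cover}
For every $\eps\in(0,1/2)$ there is $\eta>0$ such that the following holds for all sufficiently large $\Delta$ and all $\zeta\in[0,1]$. Let $H$ be a cover of maximum degree at most $\Delta$ in which $|\Gamma^H_\eps(F)|\le\zeta\Delta$ whenever $|F|\ge\eta\Delta$. If every list has size at least $(\zeta+\eps)\Delta$, then $H$ has an independent transversal.
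\end{theorem}

The hypotheses on degrees and on $\Gamma^H_\eps$ pass to induced subgraphs. We may therefore assume that all lists have size exactly $k=\lceil(\zeta+\eps)\Delta\rceil$, so $\eps\Delta\le k\le2\Delta$. Let $G$ be obtained from $H$ by making each list a clique. Its maximum degree is at most $D:=3\Delta$. Set
\[
t=\frac3\eps,\qquad c=c(\eps/2,t),\qquad b=\Bigl\lceil\frac2{c\eps}\Bigr\rceil,\qquad\delta=\frac{(c\eps)^2}{1000(1+b)} .
\]
Take $M,r,\eta_0$ from Theorem~\ref{thm:indep} for this $\delta$. Finally put $K=K(\eps/2,t,M,r)$ and $\eta=\min(\eta_0,\delta/K)$.

\subsection{A partial transversal}

We first check that $|\Gamma^G_\delta(F)|\le k$ whenever $|F|\ge\eta\Delta$. Suppose some list contains more than $2\delta|F|$ members of $F$. A vertex outside that list is adjacent to at most one of them. Since $\delta|F|\ge1$ for large $\Delta$, the set $\Gamma^G_\delta(F)$ lies inside that list. If there is no such list, then $\Gamma^G_\delta(F)\subseteq\Gamma^H_{3\delta}(F)\subseteq\Gamma^H_\eps(F)$, which has size at most $\zeta\Delta\le k$.

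Theorem~\ref{thm:indep}, with $a=k\ge\delta D$, now gives an $(M,r)$-local independent set $I$ of $G$ with $(1-2\delta)/k\le\Pp(x\in I)\le1/k$. Each list contains at most one vertex of $I$. Call a list \emph{vacant} if it contains none. Then each list is vacant with probability at most $2\delta$.

The set $I$ is also $(\eps/2,t,\eta\Delta)$-light for $H$, since $1/k\le t/D$ and $\zeta\Delta/k\le1-\eps/2$. By Theorem~\ref{thm:avoid} there are sets $J_x\subseteq N_H(x)$, with each vertex in at most $\delta\Delta$ of them, such that $I\cap N_H(x)\subseteq J_x$ with probability at least $c$. Here $c$ was fixed before $\delta$, which is what makes the completion below possible.

Call $x$ \emph{usable} if
\[
I\cap N_H(x)\subseteq J_x\qquad\text{and}\qquad|I\cap N_H(x)|\le b .
\]
As $\E|I\cap N_H(x)|\le1/\eps$, Markov's inequality shows that $x$ is usable with probability at least $c/2$.

\begin{lemma}
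\label{lem:partial}
For some outcome of the marks,
\begin{enumerate}[label=(\alph*)]
\item every list contains at least $ck/3$ usable vertices, and
\item every vertex has at most $3\delta\Delta$ neighbours in $H$ that lie in vacant lists.
\end{enumerate}
\end{lemma}

\begin{proof}
For a list $L_v$, the sets $N_H(x)$ with $x\in L_v$ are pairwise disjoint, and the expected number of usable vertices in $L_v$ is at least $ck/2$. For a vertex $x$, its $H$-neighbours lie in distinct lists, and the expected number of these lists that are vacant is at most $2\delta\Delta$. By Lemma~\ref{lem:conc}, each instance of (a) or (b) fails with probability at most $D^{-2r-5}$.

Each instance depends only on the marks within $G$-distance $r+2$ of one vertex, namely $x$ or a chosen member of $L_v$. So it shares a variable with $O(D^{2r+4})$ instances, and Lemma~\ref{lem:lll} applies.
\end{proof}

\subsection{Completing the transversal}

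\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Fix an outcome as in Lemma~\ref{lem:partial}. From now on, adjacency means adjacency in $H$. If $L_v$ is not vacant, write $i_v$ for its vertex in $I$. In every list choose a set $L'_v$ of exactly $h:=\lceil c\eps\Delta/4\rceil$ usable vertices outside $I$.

If $L_v$ is not vacant, a \emph{witness} for $v$ is a neighbour of $i_v$ in $\bigcup_wL'_w$. A witness $y$ is usable, so $i_v\in J_y$. Hence each index has at most $\delta\Delta$ witnesses, and each vertex is a witness for at most $b$ indices.

Pick $z_v\in L'_v$ uniformly and independently for every $v$. Call $v$ \emph{open} if $L_v$ is vacant or some witness for $v$ is picked. Select $z_v$ if $v$ is open, and $i_v$ otherwise. If $z_w$ is adjacent to $i_v$, then $v$ is open. So the selection is an independent transversal unless two open indices have adjacent picks.

Accordingly, a \emph{bad event} is specified by
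\begin{itemize}
\item an edge $xx'$ with $x\in L'_v$ and $x'\in L'_{v'}$,
\item a witness $y$ for $v$, omitted if $L_v$ is vacant, and
\item a witness $y'$ for $v'$, omitted if $L_{v'}$ is vacant.
\end{itemize}
It states that all the named vertices are picked. We have $y\ne x$ because $y\notin L_v$. We have $y\ne x'$ because the only neighbour of $x'$ in $L_v$ is $x\ne i_v$. The same holds for $y'$, so the only possible coincidence is $y=y'$. Discard the events naming two distinct vertices of one list, as they cannot occur. An event naming $j$ distinct vertices then has probability $h^{-j}$.

Fix $x$ and, if applicable, $y$. Sum $h^{-j'}$ over all choices of $x'$ and $y'$, where $j'$ is the number of newly named vertices. There are three cases: $L_{v'}$ is vacant, $y'$ is new, or $y'=y$. In the last case there are at most $b$ choices of $v'$, each containing at most one neighbour $x'$ of $x$. So the sum is at most
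\[
\sigma:=\frac{3\delta\Delta}h+\frac{\delta\Delta^2}{h^2}+\frac bh\le\frac{28\delta}{(c\eps)^2}+\frac bh .
\]

Now fix an index $w$. Summing over $y$ contributes a factor of at most $\delta\Delta/h\le1$. So the bad events with $w\in\{v,v'\}$ have total probability at most $\sigma$. Those with a witness in $L'_w$ have total probability at most $b\sigma$, since that witness serves at most $b$ indices. By the choice of $\delta$, we have $(1+b)\sigma\le1/16$ for large $\Delta$. Each bad event involves at most four of the variables $z_w$. Lemma~\ref{lem:lll} therefore gives a choice for which no bad event occurs.
\end{proof}

\subsection{From covers to graphs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eps<1/2$. We may also assume $\zeta\le1$, as $\chidp(G)\le\Delta+1$. Let $2\eta$ be the constant of Theorem~\ref{thm:cover} for $\eps/2$. Let $H$ be a cover of $G$ with lists of size $\lfloor(\zeta+\eps)\Delta\rfloor\ge(\zeta+\eps/2)\Delta$.

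Take $F\subseteq V(H)$ with $|F|\ge2\eta\Delta$, and let $\bar F\subseteq V(G)$ index the lists meeting $F$. Suppose $u\in\Gamma^H_{\eps/2}(F)$. Then $u$ has at least $(1-\eps)|F|$ neighbours in $F$, all in distinct lists. Hence $|\bar F|\ge\eta\Delta$, and the index of the list of $u$ lies in $\Gamma^G_\eps(\bar F)$. Two vertices of one list have disjoint neighbourhoods, so they cannot both lie in $\Gamma^H_{\eps/2}(F)$. It follows that $|\Gamma^H_{\eps/2}(F)|\le\zeta\Delta$, and Theorem~\ref{thm:cover} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vu}]
We may assume $\zeta,\eps\le1$. Put $\delta=\eps/(4s)$ and let $|F|\ge s$. A vertex of $\Gamma_\delta(F)$ is adjacent to all members of a uniformly random $s$-subset of $F$ with probability at least $1-s\delta$. Therefore
\[
|\Gamma_\delta(F)|\le\frac{\zeta\Delta}{1-s\delta}\le(\zeta+\eps/2)\Delta .
\]
Apply Theorem~\ref{thm:main} with $\delta$ in place of $\eps$.
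\end{proof}

\section{Three applications}
\label{sec:applications}

In each proof we assume $\eps\le1$, choose a small $\delta$, and bound $Y:=\Gamma_\delta(F)$ for all sets $F$ of linear size. Theorem~\ref{thm:main}, with $\delta$ in place of $\eps$, then gives the result.

\subsection{A single flag}

\begin{proof}[Proof of Corollary~\ref{cor:flag}]
Put $\delta=\eps/10$ and take $\eta$ from Theorem~\ref{thm:main}. Choose $j$ with $\eta^{-1/j}\le1+\delta$. Note that $\rho_j\le1$, since the codegrees at any vertex sum to at most $\Delta^2$. For $|F|\ge\eta\Delta$,
\[
\sum_{v,w\in F}|N(v)\cap N(w)|\ge(1-\delta)^2|F|^2|Y| .
\]
So some $v\in F$ satisfies
\[
\frac1{|F|}\sum_{w\in F\setminus\{v\}}\frac{|N(v)\cap N(w)|}\Delta\ge x:=(1-\delta)^2\frac{|Y|}\Delta-\frac1{|F|}.
\]
If $x\ge0$, convexity gives $\rho_j\ge\eta x^j$. In either case $x\le(1+\delta)\rho_j^{1/j}$. For large $\Delta$ this yields $|Y|\le(\rho_j^{1/j}+6\delta)\Delta$.
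\end{proof}

\subsection{Hypergraph edge-colouring}

\begin{proof}[Proof of Corollary~\ref{cor:hyper}]
The line graph has maximum degree at most $RD$. Put $\delta=\eps/(16R)$, and let $\eta_0$ be the constant of Theorem~\ref{thm:main}. Let $F$ be a set of at least $\eta_0D$ edges. Let $X$ be the set of vertices lying in at least $\delta|F|/R$ edges of $F$, so that $|X|\le R^2/\delta$.

Choose $e\in F$ uniformly. A given $f\in Y$ meets $e$ with probability at least $1-\delta$, and meets it outside $X$ with probability at most $\delta$. Hence
\[
(1-2\delta)|Y|\le D\;\E|e\cap X| .
\]
If $\eta$ is small enough, then $\Pp(|e\cap X|>t)\le|X|^{t+1}\eta/\eta_0\le\delta/R$. So $\E|e\cap X|\le t+\delta$, and $|Y|\le(t+\eps/2)D$. Theorem~\ref{thm:main} gives at most $(t+\eps/2)D+\delta RD\le(t+\eps)D$ colours.
\end{proof}

\subsection{Strong edge-colouring}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
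The graph $L(G)^2$ has maximum degree less than $2\Delta^2$, so we may assume $\zeta\le1$. Put $\beta=\eps/(20s)$ and $\delta=\beta^5/4$, and take $\eta$ from Theorem~\ref{thm:main}. Let $F\subseteq E(G)$ have size at least $2\eta\Delta^2$, and let $Y=\Gamma_\delta(F)$ in $L(G)^2$. It suffices to show that $|Y|\le(2\zeta+\eps/2)\Delta^2$.

We may assume $|Y|\ge\eps\Delta^2/2$. Counting adjacent pairs in $L(G)^2$ then gives $|F|,|Y|\le4\Delta^2$. Choose $e\in F$ and $f\in Y$ uniformly and independently. With probability at least $1-\delta$, some edge of $G$ joins an end of $e$ to an end of $f$.

\emph{Reduction to $O(\Delta)$ vertices.} Let $\gamma=\delta/(1/\eta+4/\eps)$, and let $Z$ be the set of vertices lying in at least $\gamma\Delta$ edges of $F\cup Y$. Then $|Z|\le16\Delta/\gamma$. For any fixed edge $g$, at most $2\gamma\Delta^2$ edges of $F\cup Y$ have an end outside $Z$ that is adjacent to an end of $g$. So $e$ and $f$ are joined by an edge with an end outside $Z$ with probability at most $2\gamma\Delta^2(1/|F|+1/|Y|)\le\delta$. They are therefore joined by an edge of $G[Z]$ with probability at least $1-2\delta$.

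Take a set $Z'$ of $5\Delta$ new vertices. In each edge of $F\cup Y$, replace the ends outside $Z$ by vertices of $Z'$, in such a way that distinct edges become distinct pairs. This is possible because degrees are at most $\Delta$ and $\binom{5\Delta}2\ge8\Delta^2$. Let $A$ be the adjacency function of $G[Z]$, extended by zero to $Z\cup Z'$, and let $n=|Z\cup Z'|=O(\Delta)$. Write $e=ab$ and $f=cd$ after the replacement, with the ends in random order, and put
\[
\Pi(A):=(1-A(a,c))(1-A(a,d))(1-A(b,c))(1-A(b,d)).
\]
We have shown that $\E\,\Pi(A)\le2\delta$.

\emph{Regularity.} Apply Lemma~\ref{lem:fk} to $A$ and the partition $\{Z,Z'\}$, with a constant $\theta$ so small that $\theta n^4\le\delta|F||Y|$. Replace $A$ by $\bar A$ in $\Pi$, one factor at a time. When the factor at $(a,c)$ is replaced, fix $b$ and $d$. The other factors, together with the indicators of $ab\in F$ and $cd\in Y$, then have the form $f_1(a)f_2(c)$ with $f_1,f_2$ taking values in $[0,1]$. The same holds for the other three factors. Each replacement thus changes the expectation by at most $\theta n^4/(4|F||Y|)$, so $\E\,\Pi(\bar A)\le3\delta$.

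By Markov's inequality, the probability that all four values of $\bar A$ in $\Pi(\bar A)$ are at most $1-\beta$ is at most $3\delta/\beta^4=3\beta/4$. Only $O(1)$ vertices lie in parts of size less than $s$, so $e$ has an end in such a part with probability $o(1)$. Hence we can fix $e=ab$, with both ends in parts of size at least $s$, so that at least $(1-\beta)|Y|$ edges of $Y$ have an end in $T_a\cup T_b$, where
\[
T_a:=\{c:\bar A(a,c)>1-\beta\}\subseteq Z
\]
and $T_b$ is defined in the same way.

If $T_a$ is nonempty, the part containing $a$ lies in $Z$, and the density of $G$ between that part and $T_a$ exceeds $1-\beta$. A random $s$-subset of the part therefore has on average at least $(1-s\beta)|T_a|$ common neighbours. So $|T_a|\le\zeta\Delta/(1-s\beta)$, and likewise for $T_b$. Every vertex of $Z$ lies in at most $\Delta$ edges of $Y$, whence
\[
|Y|\le\frac{2\zeta\Delta^2}{(1-\beta)(1-s\beta)}\le(2\zeta+\eps/2)\Delta^2 .\qedhere
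\]
\end{proof}

\end{document}
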